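# The maximal Calderón commutator is of weak type (1,1) below L log L

Claude

*Autonomous unpublished manuscript*

## 1. Known results and the new theorems

Let $d\ge2$, let $\Omega$ be homogeneous of degree zero and integrable on $S^{d-1}$, and let $a_1,\dots,a_q$ be Lipschitz functions, where $q\ge0$. Put
$$T^*_{\Omega,\mathbf a}f(x)=\sup_{\epsilon>0}\Big|\int_{|x-y|>\epsilon}\frac{\Omega(x-y)}{|x-y|^{d+q}}\prod_{\nu=1}^q\big(a_\nu(x)-a_\nu(y)\big)f(y)\,dy\Big|,$$
$$M_\Omega f(x)=\sup_{r>0}r^{-d}\int_{|z|<r}|\Omega(z)f(x-z)|\,dz .$$
For $q=1$ this is the maximal Calderón commutator $T^*_{\Omega,a}$, with cancellation condition
$$\int_{S^{d-1}}\Omega(\theta)\theta_j\,d\theta=0,\qquad 1\le j\le d.\tag{1.1}$$

Hu, Lai, Tao and Xue [HLTX] proved that $T^*_{\Omega,a}$ is of weak type $L\log\log L$ when $\Omega\in L\log L$ satisfies (1.1). Building on Lai's theorem for convolution operators [L], Lai and Xu removed the double logarithm. Theirs is the best previous result.

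**Theorem A** [LX]. *If $\Omega\in L\log L(S^{d-1})$ satisfies (1.1) and $\nabla a\in L^\infty$, then $T^*_{\Omega,a}$ is of weak type $(1,1)$.*

We weaken the hypothesis on $\Omega$. For even $\Omega$, the method of rotations gives $L^p$ bounds, $1<p<\infty$, assuming only $\Omega\in L^1$. At $p=1$, the condition $L\log L$ goes back to Christ and Rubio de Francia [CR] and Seeger [S]. Whether $L^1$ suffices for $M_\Omega$ is a question of Stein.

To my knowledge, no Orlicz class larger than $L\log L$ was known to suffice, even for $M_\Omega$ or for odd convolution kernels in the plane. There are extensions of other kinds, which I do not claim to contain. Stefanov [St] treats planar $H^1$ kernels under conditions on the atoms, and Chen and Ji [CJi] treat $M_\Omega$ using Hausdorff–Choquet spaces.

Let
$$\Psi(t)=t\,\big(\log(e+t)\big)^{1/2}\big(\log\log(e^2+t)\big)^2 .$$
Let $\mathcal P_d$ be the class of kernels $\Omega(x)=\Omega_0(x_1,x_2)$ with $[\Omega]:=1+\int_{S^1}\Psi(|\Omega_0|)<\infty$. Thus $\mathcal P_2$ is the whole Orlicz class $\Psi(L)(S^1)$, which contains $L(\log L)^\beta(S^1)$ for every $\beta>1/2$.

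**Theorem 1.** *Let $\Omega\in\mathcal P_d$. Then $\|M_\Omega f\|_{L^{1,\infty}}\le C_d[\Omega]\|f\|_1$. If moreover $\Omega(-x)=(-1)^{q+1}\Omega(x)$, then*
$$\|T^*_{\Omega,\mathbf a}f\|_{L^{1,\infty}}\le C_{d,q}\,[\Omega]\prod_{\nu=1}^q\|\nabla a_\nu\|_\infty\,\|f\|_1 .$$

**Theorem 2.** *Let $\Omega$ satisfy (1.1) and let $\nabla a\in L^\infty$. Suppose $\Omega=\Omega'+\Omega''$, where $\Omega'\in L\log L(S^{d-1})$ and $\Omega''\in\mathcal P_d$ is even. Then $T^*_{\Omega,a}$ is of weak type $(1,1)$.*

*In particular, for $d=2$ it suffices that the odd part of $\Omega$ lie in $L\log L$ and the even part in $L(\log L)^\beta$ for some $\beta>1/2$.*

Even functions satisfy (1.1), so Theorem 2 follows by applying Theorem A to $\Omega'$ and Theorem 1 to $\Omega''$. The proof of Theorem 1 does not use Theorem A.

Theorem 2 is strictly stronger than Theorem A in every dimension, although for $d\ge3$ the new kernels depend on only two variables. The different treatment of the odd part is natural. For linear $a$ it produces an even convolution kernel, and for those $L\log L$ is the optimal Orlicz class (see [B]). I do not know whether the exponent $1/2$ is optimal.

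**Idea of the proof.** Suppose $\|\Omega\|_1\le1$ and $\|\Omega\|_\infty\le2^n$. Earlier proofs treat the $O(n)$ scales just above each Calderón–Zygmund cube by the triangle inequality, which causes the full logarithm. We do this for only about $\sqrt n$ scales per direction. Smaller scales fall into an exceptional set. On larger scales, each direction can be replaced by one of at most about $\sqrt n$ smooth angular bumps, with an error that is small by orthogonality. Each bump costs only $\log^3n$.

The division into exceptional, $L^1$ and $L^2$ ranges is in the spirit of Seeger, Tao and Wright [STW]. Combining angular orthogonality with a positive $TT^*$ bound is an idea from [S].

## 2. Reduction to a model

Write $z=x-y=(z_1,z_2,z'')$ and $(\theta,\sigma)=(z_2,z'')/z_1$. If $d=2$, ignore $z''$ and $\sigma$. Assume $\|\nabla a_\nu\|_\infty\le1$, and fix:

- a smooth $\psi$ supported in $\{1/8\le|t|\le1\}$ with $\int\psi=0$, and put $\psi_k(t)=2^{-k}\psi(2^{-k}t)$;
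- a $C^1$ function $\varphi$ on $[0,1]\times\mathbb R^{d-2}$ that vanishes for $|\sigma|\ge1$.

For $w\in L^1([0,1))$, extended by zero, let $T_k^w$ have kernel
$$K_k^w(x,y)=\frac{m_k(x,y)}{|z_1|}\,w(\theta),\qquad m_k(x,y)=\frac{\psi_k(z_1)\varphi(\theta,\sigma)}{|z_1|^{d-2}}\prod_\nu\frac{a_\nu(x)-a_\nu(y)}{z_1}.$$
Implicit constants depend only on $d,q,\psi$ and $\|\varphi\|_{C^1}$. On $\{0\le\theta\le1\}$ we have $|m_k|+2^k|\nabla m_k|\lesssim2^{-(d-1)k}$. In particular,
$$\int|K_k^w(x,y)|\,dx\lesssim\|w\|_1.\tag{2.1}$$

The index $k$ ranges over an arbitrary finite interval of integers. For a sequence of functions $h_k$, write
$$[h_k]^*=\sup_{k_0}\Big|\sum_{k>k_0}h_k\Big|.$$

We use the following one-dimensional case of the Christ–Journé theorem [CJ, SSS]. If $|\epsilon_k|\le1$, the standard kernel
$$\sum_k\epsilon_k\psi_k(t-t')\prod_\nu\frac{A_\nu(t)-A_\nu(t')}{t-t'}$$
defines an operator on $L^2(\mathbb R)$ of norm $\lesssim\prod_\nu\|A_\nu'\|_\infty$. By Cotlar's inequality the same holds for its maximal truncation. Substituting $z=t(1,\theta,\sigma)$ and applying Minkowski's inequality gives
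$$\big\|[\epsilon_kT_k^wf]^*\big\|_2\lesssim\|w\|_1\|f\|_2.\tag{2.2}$$

Let $f$ be bounded with compact support. Let $b=\sum_Qb_Q$ be the bad part of its dyadic Calderón–Zygmund decomposition at height $1$. Thus
$$\int b_Q=0,\qquad\|b_Q\|_1\lesssim|Q|,\qquad\sum_Q|Q|\le\|f\|_1,\qquad\|f-b\|_2^2\lesssim\|f\|_1.$$

**Proposition 3.** *Let $n\ge2$ be an integer, $\|w\|_1\le1$ and $\|w\|_\infty\le2^n$. There are a set $E$ and a function $G\ge0$ with*
$$|E|\lesssim n^{-1}\|f\|_1,\qquad\|G\|_1\lesssim\sqrt n\,\log^2n\,\|f\|_1,$$
*such that $[T_k^wb]^*\le G+C$ almost everywhere outside $E\cup\bigcup_Q3Q$.*

**Proof of Theorem 1, given Proposition 3.** For general $w$, let $w_0=w1_{\{|w|\le2\}}$ and $w_j=w1_{\{2^{2^{j-1}}<|w|\le2^{2^j}\}}$ for $j\ge1$. Put $c_j=\|w_j\|_1+2^{-2^j}$ and $n_j=2^{j+1}$. Proposition 3 applies to $w_j/c_j$ with $n=n_j$, and
$$A:=\sum_jc_j\sqrt{n_j}\log^2n_j\lesssim1+\int\Psi(|w|).$$
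Outside a set of measure $O(\|f\|_1)$ we get $[T_k^wb]^*\le\sum_jc_jG_j+CA$, where $\|\sum_jc_jG_j\|_1\lesssim A\|f\|_1$. Together with (2.2) for $f-b$, this gives $|\{[T^w_kf]^*>C'A\}|\lesssim\|f\|_1$. By homogeneity,
$$\big\|[T_k^wf]^*\big\|_{L^{1,\infty}}\lesssim\Big(1+\int\Psi(|w|)\Big)\|f\|_1.\tag{2.3}$$
For fixed $x$ we have $T_k^wf(x)=0$ for large $k$. So by Fatou's lemma, (2.3) also holds with $k$ ranging over $\mathbb Z$.

Next take a smooth $\rho\ge0$ supported in $\{1/8\le|t|\le1/2\}$ and equal to $1$ on $\{1/6\le|t|\le1/3\}$. For $\varphi\ge0$, define the positive operator $\mathcal A_k$ like $T_k^{|w|}$, with $q=0$ and $\rho$ in place of $\psi$. Then
$$\mathcal A_{k_0}|f|=\sum_{k\ge k_0}(\mathcal A_k-\mathcal A_{k+1})|f|.$$
The differences are model operators with $\psi(t)=\rho(t)-\frac12\rho(t/2)$. Hence $\sup_k\mathcal A_k|f|$ also obeys the bound (2.3).

Now let $\Omega\in\mathcal P_d$ have the stated parity. Splitting the $(z_1,z_2)$-plane into four double sectors and rotating, we may assume that $\Omega$ is supported in $\{0\le\theta<1\}$. With $w(\theta)=\Omega_0(1,\theta)$, the kernel of $T^*_{\Omega,\mathbf a}$ is
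$$\frac{w(\theta)\varphi(\theta,\sigma)}{z_1|z_1|^{d-1}}\prod_\nu\frac{a_\nu(x)-a_\nu(y)}{z_1},\qquad\varphi=(1+\theta^2+|\sigma|^2)^{-(d+q)/2}.$$

If $d\ge3$, split $\varphi$ smoothly into a piece with $|\sigma|\le1$ (numbered $p=0$) and pieces with $2^{p-2}\le|\sigma|\le2^p$, $p\ge1$. In piece $p$, substitute $x''=2^p\tilde x''$ and divide each $a_\nu$ by $2^p$. The result is $2^{p(d-2)+pq-p(d+q)}=4^{-p}$ times a kernel of the same form, with $\varphi$ supported in $|\sigma|\le1$ and uniformly bounded in $C^1$. Geometrically decaying bounds can be summed in $L^{1,\infty}$, so it suffices to treat one piece.

On each piece the original distance $|z|$ is comparable to $2^p|z_1|$. Write $1/t=\sum_k\psi_k(t)$ with $\psi$ odd. Each truncated integral then differs from some $\sum_{k>k_0}T_k^wf$ by $O(\sup_k\mathcal A_k|f|)$. For $M_\Omega$, replace $|\Omega(z)|$ by $|\Omega(z)|+|\Omega(-z)|$; its piece $p$ is then $O(4^{-p}\sup_k\mathcal A_k|f|)$ in the new variables. This proves Theorem 1 for bounded, compactly supported $f$.

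For $f\in L^1$, the truncated integrals converge absolutely almost everywhere, as one sees by integrating in $x$ over a ball. The general case follows by truncating $f$ and using Fatou's lemma. ∎

## 3. Five lemmas

An *arc* is a dyadic interval $\omega\subset[0,1)$, with left endpoint $\theta_\omega$. Put
$$R_{\omega,k}=\{z:\ |z_2-\theta_\omega z_1|\le2^k|\omega|,\ \ |z_j|\le2^k\text{ for }j\ne2\}\subset[-2^k,2^k]^d.$$
If $\omega\subset\omega'$ and $|\omega'|=2^l|\omega|$, then
$$R_{\omega,k}\subset R_{\omega',k},\qquad R_{\omega',k-l}\subset2R_{\omega,k}.\tag{3.1}$$

Let $\chi_{\omega,k}=|R_{\omega,k}|^{-1}1_{R_{\omega,k}}$. If $v$ is supported in $\omega$, then
$$|K_k^v(x,y)|\lesssim\|v\|_\infty|\omega|\,\chi_{\omega,k}(x-y).\tag{3.2}$$

Let $\langle F\rangle_{\omega,k}(y)$ be the average of $F$ over $y+2R_{\omega,k}$. Let $M_\omega$ be the uncentred maximal operator over these boxes, with $k\in\mathbb Z$. A linear change of variables shows that $M_\omega$ is of weak type $(1,1)$ uniformly in $\omega$.

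**Lemma 4.** *Let $F_k\ge0$, and suppose $\langle\sum_{k'\le k}F_{k'}\rangle_{\omega,k}(y)\le A$ whenever $F_k(y)\ne0$. Then*
$$\Big\|\sum_k\chi_{\omega,k}*F_k\Big\|_2^2\lesssim A\sum_k\|F_k\|_1.$$

*Proof.* The left side is at most $2\sum_k\int F_k\sum_{k'\le k}\chi_{\omega,k}*\chi_{\omega,k'}*F_{k'}$. For $k'\le k$ we have $\chi_{\omega,k}*\chi_{\omega,k'}\le|R_{\omega,k}|^{-1}1_{2R_{\omega,k}}$. ∎

**Lemma 5.** *Let $P,P'$ be parallelepipeds centred at $0$ with $P'\subset2P$, and let $F\ge0$. Let $Y$ be the set of $y$ for which the average of $F$ over $y+P'$ is less than $\eta$ times its average over $y+P$. Then $\int_YF\lesssim\eta\|F\|_1$.*

*Proof.* Tile $\mathbb R^d$ by translates $S$ of $\frac12P'$. If $y\in S\cap Y$, then $S\subset y+P'$, so
$$\int_SF\le\eta\frac{|P'|}{|P|}\int_{S+P}F.$$
If $x\in S+P$, then $S\subset x+3P$. Hence the sets $S+P$ overlap $O(|P|/|P'|)$ times. Sum over the tiles that meet $Y$. ∎

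The next use of the Rademacher–Menshov theorem follows Krause and Lacey [KL] and Lai [L].

**Lemma 6.** *Let $\mathcal J$ be a finite set of dyadic cubes, and let $h_J$ be supported in $3J$. Suppose $\|\sum_J\epsilon_Jh_J\|_2^2\le A$ for all $\epsilon_J\in\{0,\pm1\}$. Then for $H\ge2$ and $t>0$,*
$$\Big|\Big\{\sup_r\Big|\sum_{\ell(J)>r}h_J\Big|>t\Big\}\Big|\lesssim H^{-1}\sum_J|J|+t^{-2}A\log^2H.$$

*Proof.* The triples of dyadic cubes split into $3^d$ families, in each of which any two members are nested or disjoint [LN]. It suffices to treat one family.

Let $H_\gamma$ be the sum of those $h_J$ for which $3J$ lies in exactly $\gamma$ of the cubes $3J'$, $J'\in\mathcal J$. The cubes $3J$ containing a given $x$ form a chain, so each sum in the statement is an initial sum of $\sum_\gamma H_\gamma(x)$. The chain has length at most $H$ outside a set of measure $3^dH^{-1}\sum|J|$. Finally, the Rademacher–Menshov theorem gives $\|\max_{m\le H}|\sum_{\gamma\le m}H_\gamma|\|_2^2\lesssim A\log^2H$. ∎

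The following orthogonality lemma allows the angular functions to depend arbitrarily on $y$.

**Lemma 7.** *Let $\mathcal F$ be a family of disjoint arcs with $\alpha\sum_{\omega\in\mathcal F}|\omega|\lesssim1$, and let $\Lambda\ge1$. Let $f_k$ be bounded and compactly supported. Let $w_{\omega,k,y}$ be jointly measurable functions, supported in $\omega$, with integral zero and $|w_{\omega,k,y}|\lesssim\alpha$. Assume that $w_{\omega,k,y}=0$ unless*
$$\alpha|\omega|\Big\langle\sum_{k'\le k}|f_{k'}|\Big\rangle_{\omega,k}(y)\lesssim\Lambda^{-2}.\tag{3.3}$$
*Put*
$$h_k(x)=\sum_{\omega\in\mathcal F}\int K_k^{w_{\omega,k,y}}(x,y)f_k(y)\,dy,\qquad X=\sum_k\|f_k\|_1.$$
*Let $\mathcal J$ consist, for each $k$, of the dyadic cubes $J$ of side $2^k$ with $f_k1_J\ne0$. Then for $0<t\le1$ and $H\ge2$,*
$$|\{[h_k]^*>t\}|\lesssim H^{-1}\sum_{J\in\mathcal J}|J|+t^{-2}\Lambda^{-1}X\log^2H.$$

*Proof.* Put
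$$P_\omega=\alpha|\omega|\sum_k\chi_{\omega,k}*\big(|f_k|1_{\{y:\,w_{\omega,k,y}\ne0\}}\big).$$
By Lemma 4 and (3.3), $\|P_\omega\|_2^2\lesssim\alpha|\omega|\Lambda^{-2}X$. Therefore
$$\sum_\omega\|P_\omega\|_2^2\lesssim\Lambda^{-2}X.\tag{3.4}$$

We split the kernels into parts of two kinds. For the first kind, the sum over $k$ of the $L^1$ norms of the contributions is $O(\Lambda^{-1}X)$. For the second kind, the sum over $k$ of the contributions has squared $L^2$ norm $O(\Lambda^{-1}X)$, even when $f_k$ is replaced by any $\tilde f_k$ with $|\tilde f_k|\le|f_k|$. Chebyshev's inequality handles the first kind. Lemma 6 handles the second, with $h_J$ the contribution of $f_k1_J$.

*Long arcs.* At most $\Lambda$ arcs have $|\omega|>1/\Lambda$. By (3.2), each contributes $O(P_\omega)$. By Cauchy–Schwarz and (3.4), their sum is of the second kind.

*Crowded arcs.* Let $r_\omega(\tau)=|\omega|+|\tau-\theta_\omega|$, and consider the Marcinkiewicz function
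$$\Sigma(\tau)=\sum_{\omega\in\mathcal F}|\omega|^2r_\omega(\tau)^{-2},\qquad\int_{\mathbb R}\Sigma=2\sum_\omega|\omega|.$$
Call $\omega$ *crowded* if $\Sigma>\Lambda$ throughout $\omega$. The crowded arcs satisfy $\alpha\sum|\omega|\lesssim\Lambda^{-1}$. By (2.1), they are of the first kind.

For any finite set $\mathcal F'$ of uncrowded arcs, we claim that
$$\sum_{\omega\in\mathcal F'}|\omega|^2r_\omega(\tau)^{-2}\le4\Lambda\qquad\text{for all }\tau\in\mathbb R.\tag{3.5}$$
Choose $\omega_0\in\mathcal F'$ minimizing $r_\omega(\tau)$, and $\tau'\in\omega_0$ with $\Sigma(\tau')\le\Lambda$. Then $|\tau-\tau'|\le r_{\omega_0}(\tau)$. Hence $r_\omega(\tau')\le2r_\omega(\tau)$ for all $\omega\in\mathcal F'$, which gives (3.5).

*The remaining arcs.* Let $\omega$ be uncrowded with $|\omega|\le1/\Lambda$. The primitive $W(\theta)=\int_{-\infty}^\theta w_{\omega,k,y}$ vanishes outside $\omega$, and $|W|\lesssim\alpha|\omega|$. The function
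$$U_{\omega,k}(x,y)=\operatorname{sgn}(z_1)\,m_k(x,y)\,W(z_2/z_1)$$
is Lipschitz in $x$. Let $\partial_\omega=\partial_{x_1}+\theta_\omega\partial_{x_2}$, so that $\partial_\omega(z_2/z_1)=(\theta_\omega-\theta)/z_1$. The bounds for $m_k$ and $\nabla m_k$ give
$$\big|K_k^{w_{\omega,k,y}}-\partial_{x_2}U_{\omega,k}\big|+|\partial_\omega U_{\omega,k}|\lesssim\alpha|\omega|^2\chi_{\omega,k}(x-y).$$
Since $|\omega|\le1/\Lambda$, the differences $K-\partial_{x_2}U$ are of the first kind.

Put $V_\omega=\sum_k\int U_{\omega,k}(\cdot,y)\tilde f_k(y)\,dy$. Then $|\partial_{x_2}V_\omega|+|\omega|^{-1}|\partial_\omega V_\omega|\lesssim P_\omega$. With $\tau=-\xi_1/\xi_2$ we have
$$\frac{r_\omega(\tau)}{|\omega|}\,|\xi_2\widehat V_\omega(\xi)|=|\xi_2\widehat V_\omega(\xi)|+|\omega|^{-1}|(\xi_1+\theta_\omega\xi_2)\widehat V_\omega(\xi)|.$$
Cauchy–Schwarz in $\omega$, (3.5), Plancherel's theorem and (3.4) now give
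$$\Big\|\sum_{\omega\in\mathcal F'}\partial_{x_2}V_\omega\Big\|_2^2\lesssim\Lambda\sum_\omega\|P_\omega\|_2^2\lesssim\Lambda^{-1}X.$$
The series over all remaining arcs converges absolutely in $L^1$, so Fatou's lemma extends the bound to it. This part is therefore of the second kind. ∎

Fix $u\in C_c^\infty(0,1)$ with $u\ge0$ and $\int u=1$. Put $u_\omega(\theta)=|\omega|^{-1}u((\theta-\theta_\omega)/|\omega|)$.

**Lemma 8.** *Let $N\ge2$, and let $I(y)$ be a measurably chosen interval of at most $N$ integers. Then, uniformly in $\omega$,*
$$\big\|[T_k^{u_\omega}(h1_{\{y:\,k\in I(y)\}})]^*\big\|_{L^{1,\infty}}\lesssim\log^2N\,\|h\|_1.$$

*Proof.* The substitution $x_2=\theta_\omega x_1+|\omega|\tilde x_2$ preserves the form of the model. It at most doubles the Lipschitz constants and does not increase $\|\varphi\|_{C^1}$. So we may assume $\omega=[0,1)$. Then $K_k^u$ is supported where $|z|\approx2^k$, and $|K_k^u|+2^k|\nabla K_k^u|\lesssim2^{-dk}$.

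Split $I(y)$ into maximal dyadic blocks of integers. There are at most two of each length $2^p\le N$. Fix $p$. For a dyadic block $\Delta$ of length $2^p$, put $S_\Delta=\sum_{k\in\Delta}T_k^u$. Let $h_\Delta$ be $h$ restricted to the set where $\Delta$ is one of the maximal blocks, so that $\sum_\Delta|h_\Delta|\le2|h|$.

Taking adjoints in (2.2) and averaging over signs gives $\sum_\Delta\|S_\Delta^*\phi\|_2^2\lesssim\|\phi\|_2^2$. Thus $(h_\Delta)\mapsto\sum_\Delta S_\Delta h_\Delta$ is bounded from $L^2(\ell^2)$ to $L^2$. It has a standard $\ell^2$-valued kernel, with constants independent of $p$.

By vector-valued Calderón–Zygmund theory, its maximal truncation maps $L^1(\ell^2)$ to $L^{1,\infty}$. Truncating in $k$ instead changes it by at most a multiple of the Hardy–Littlewood maximal function of $h$. Adding these $O(\log N)$ weak type estimates costs $O(\log^2N)$. ∎

## 4. Proof of Proposition 3: distant scales

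Put $N=16n$ and $B_j=\sum_{\ell(Q)=2^j}b_Q$, so that $T_k^wb=\sum_sT_k^wB_{k-s}$. The terms with $s\le0$ are supported in $\bigcup3Q$.

For $s\ge0$, the cubes of side at most $2^{k-s}$ that meet $y+2R_{\omega,k}$ lie in a set of measure $O(2^{dk}(|\omega|+2^{-s}))$. Hence
$$\Big\langle\sum_{j\le k-s}|B_j|\Big\rangle_{\omega,k}\lesssim1+\frac{2^{-s}}{|\omega|}.\tag{4.1}$$

Fix $s>N$ and put $v=2^{-n}w$. Let $\mathcal F$ be the set of all arcs of length $2^{-\lfloor s/2\rfloor}$. Write $v=\bar v+\sum_{\omega\in\mathcal F}v_\omega$, where $\bar v$ equals the average of $v$ on each arc and $v_\omega=(v-\bar v)1_\omega$.

For $\phi\in C_c^1(0,1)$, differentiation gives $\int|\nabla_yK_k^\phi|\,dx\lesssim2^{-k}\|\phi'\|_1$. Since $\bar v$ has total variation $O(2^{s/2})$, approximation gives
$$\int|K_k^{\bar v}(x,y)-K_k^{\bar v}(x,y')|\,dx\lesssim2^{s/2-k}|y-y'|.$$
As $\int b_Q=0$, it follows that $\sum_k\|T_k^{\bar v}B_{k-s}\|_1\lesssim2^{-s/2}\|f\|_1$.

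Apply Lemma 7 to the $v_\omega$ with
$$f_k=B_{k-s},\quad\alpha=1,\quad\Lambda=2^{s/4},\quad H=2^{(d+1)s},\quad t=2^{-s/16}.$$
Condition (3.3) follows from (4.1), and $\sum|J|\le2^{ds}\|f\|_1$. Altogether,
$$\big|\{[T_k^vB_{k-s}]^*>2\cdot2^{-s/16}\}\big|\lesssim s^22^{-s/8}\|f\|_1\lesssim2^{-s/16}\|f\|_1.$$
Summing over $s>16n$ shows that $\sum_{s>N}[T_k^wB_{k-s}]^*\lesssim1$ outside a set of measure $O(2^{-n}\|f\|_1)$.

## 5. Proof of Proposition 3: nearby scales

It remains to estimate $[T_k^wf_k]^*$, where $f_k=\sum_{s=1}^NB_{k-s}$. We have $f_k(y)=b(y)1_{\{k\in Z(y)\}}$, where $Z(y)$ is an interval of at most $N$ integers. In particular, $\sum_k\|f_k\|_1\lesssim n\|f\|_1$. Set
$$\eta=n^{-4},\quad\delta=n^{-21},\quad\delta_1=\eta\delta/2,\quad g=\lceil29\log_2n\rceil,\quad L=\lceil g^2\sqrt n\rceil.$$
All choices below are determined by countably many measurable conditions.

### Step 1. Marked arcs

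The *index* $i(\omega)$ is the least integer $i\ge0$ such that $|w|$ has average at most $2^i$ on every arc containing $\omega$. Then $i([0,1))=0$ and $i(\omega)\le n$. Put
$$\mu(\omega)=2^{i(\omega)}|\omega|.$$
On passing from an arc to a child, one of two things happens:

- the index is unchanged and $\mu$ is halved;
- the index rises by one and $\mu$ is unchanged.

In the second case we call the child a *top*. We also call $[0,1)$ a top. Note that $\mu\le1$.

Tops of a given index $i$ are disjoint, and for $i\ge1$ each satisfies $\mu(\omega)\le2\int_\omega|w|$. Every arc $\omega$ lies in a unique top $\hat\omega$ of the same index. Its *depth* is $\log_2(|\hat\omega|/|\omega|)$. The family $\mathcal F_{i,p}$ of arcs of index $i$ and depth $p$ is disjoint, and
$$\sum_{\omega\in\mathcal F_{i,p}}\mu(\omega)\le2.\tag{5.1}$$

Let $\mathcal C$ be the union of the $\mathcal F_{i,p}$ with $p\le g$. Let $\mathcal C(\theta)$ be the chain of its members that contain $\theta$. This chain has at most $(n+1)(g+1)\lesssim n^2$ elements.

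Let $\omega^\uparrow$ be the arc containing $\omega$ of length $\min(1,2^L|\omega|)$. Call $\omega$ *flat* if
$$\mu(\omega^\uparrow)<2^g\mu(\omega).$$
Since $L\ge g$, a flat arc has depth less than $g$.

For $\theta\in\omega$, let $\omega^\sharp\subsetneq\omega$ be the largest arc containing $\theta$ with $\mu(\omega^\sharp)=\mu(\omega)/2$. The *marked arcs* of $\theta$ are
$$\mathcal M(\theta)=\{\omega^\sharp:\ \omega\ni\theta,\ \omega\text{ flat}\}.$$
The parent of $\omega^\sharp$ is either $\omega$ or a top, so $\mathcal M(\theta)\subset\mathcal C(\theta)$. We claim that
$$\#\mathcal M(\theta)\le g+\frac{2gn}{L}\lesssim\frac{\sqrt n}{\log n}.\tag{5.2}$$

We must count the integers $m\ge0$ such that $\mu(\omega)=2^{-m}$ for some flat $\omega\ni\theta$. If $m\ge g$, then $\mu(\omega^\uparrow)<1$, so there are exactly $L$ steps from $\omega^\uparrow$ to $\omega$. Fewer than $g$ of these halve $\mu$. Thus at least $L/2$ of them produce tops containing $\theta$ with $2^{-m}\le\mu<2^{g-m}$. At most $n$ tops other than $[0,1)$ contain $\theta$, and each is counted for at most $g$ values of $m$. This proves (5.2).

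### Step 2. The exceptional set

Define
$$\kappa(y,\theta)=\sup\{k\in\mathbb Z:\ \mu(\omega)\langle|b|\rangle_{\omega,k}(y)>n^2\text{ for some arc }\omega\ni\theta\},$$
with $\sup\emptyset=-\infty$. The ratio $\mu(\omega)/|R_{\omega,k}|$ is a constant times $2^{i(\omega)-dk}$. Hence $\kappa<\infty$, and by (3.1) we may replace $\omega$ by $\hat\omega$ in the definition. Put
$$E_0=\bigcup_{\omega\text{ a top}}\{M_\omega b>n^2/\mu(\omega)\}.$$
By (5.1), $|E_0|\lesssim n^{-1}\|f\|_1$.

Suppose $m_k(x,y)\ne0$ and $k\le\kappa=\kappa(y,\theta)$, where $\theta=z_2/z_1\in[0,1)$. Then $x\in y+R_{\omega,\kappa}\subset E_0$, where $\omega$ is a top attaining the supremum. So triples $(k,y,\theta)$ with $k\le\kappa(y,\theta)$ contribute nothing outside $E_0$.

### Step 3. Only flat arcs have significant density

Call $(y,\theta)$ *regular* if, for every $k\in Z(y)$ and every $\omega\in\mathcal C(\theta)$,
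$$\min\Big(\langle|f_k|\rangle_{\omega^\uparrow,k-l}(y),\ \langle|f_k|\rangle_{\omega^\sharp,k}(y)\Big)\ge\eta\,\langle|f_k|\rangle_{\omega,k}(y),\qquad2^l=\frac{|\omega^\uparrow|}{|\omega|}.\tag{5.3}$$
For each $\theta$, Lemma 5 and (3.1) give
$$\int_{\{y:\,(y,\theta)\text{ not regular}\}}|b|\lesssim\eta n^2\sum_k\|f_k\|_1\lesssim n^{-1}\|f\|_1.$$

By (2.1), the irregular pairs contribute $O(\|f\|_1)$ in $L^1$, summed absolutely over $k$. In the same way, the triples with $\kappa(y,\theta)<k\le\kappa(y,\theta)+L$ contribute $O(L\|f\|_1)$. Since $L\lesssim\sqrt n\log^2n$, both contributions may be put into $G$.

We may therefore replace $w$, in the kernel $K_k^w(x,y)$, by $w1_{\Theta_{k,y}}$, where
$$\Theta_{k,y}=\{\theta:\ (y,\theta)\text{ regular},\ k\in Z(y),\ k>\kappa(y,\theta)+L\}.$$
Define
$$D_{\omega,k}(y)=\mu(\omega)\big(1+\langle|f_k|\rangle_{\omega,k}(y)\big).$$

**Claim.** *If $\theta\in\Theta_{k,y}$, $\omega\in\mathcal C(\theta)$ and $D_{\omega,k}(y)>\delta$, then $\omega^\sharp\in\mathcal M(\theta)$ and $D_{\omega^\sharp,k}(y)>\delta_1$.*

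Indeed, $k-l>\kappa(y,\theta)$ and $|f_k|\le|b|$. So (5.3) gives
$$2n^2\ge\mu(\omega^\uparrow)\big(1+\langle|f_k|\rangle_{\omega^\uparrow,k-l}(y)\big)>\eta\delta\,\frac{\mu(\omega^\uparrow)}{\mu(\omega)}.$$
Hence $\mu(\omega^\uparrow)/\mu(\omega)<2n^{27}\le2^g$, and $\omega$ is flat. The bound for $D_{\omega^\sharp,k}$ follows from (5.3) and $\mu(\omega^\sharp)=\mu(\omega)/2$.

### Step 4. Replacing each direction by a smooth bump

For $\theta\in\Theta_{k,y}$, let $\omega^*=\omega^*(k,y,\theta)$ be the smallest $\omega\in\mathcal M(\theta)$ such that
$$D_{\omega,k'}(y)>\delta_1\quad\text{for some }k'\in Z(y)\text{ with }k'\ge k.\tag{5.4}$$
Such an arc exists by the Claim, because $D_{[0,1),k}\ge1$. The choice has two properties.

**(a)** For fixed $y,\theta,\omega$, the set of $k$ with $\theta\in\Theta_{k,y}$ and $\omega^*=\omega$ is an interval. This holds because the set of arcs satisfying (5.4) shrinks as $k$ grows.

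**(b)** Every $\omega\in\mathcal C(\theta)$ with $\omega\subseteq\omega^*$ has $D_{\omega,k}(y)\le\delta$. Otherwise the Claim would give a smaller marked arc satisfying (5.4).

For $\omega\in\mathcal C(\theta)$, let $\nu_{\omega,\theta}=u_{\omega'}$ if $\omega'$ is the next smaller member of $\mathcal C(\theta)$. If there is none, let $\nu_{\omega,\theta}$ be the unit point mass at $\theta$. By telescoping, that point mass equals
$$u_{\omega^*}+\sum_{\omega\in\mathcal C(\theta),\ \omega\subseteq\omega^*}(\nu_{\omega,\theta}-u_\omega).$$
Integrating against $w(\theta)\,d\theta$ over $\Theta_{k,y}$ gives
$$w1_{\Theta_{k,y}}=\int_{\Theta_{k,y}}w(\theta)\,u_{\omega^*(k,y,\theta)}\,d\theta+\sum_{\omega\in\mathcal C}w_{\omega,k,y},\tag{5.5}$$
where
$$w_{\omega,k,y}=\int_{\{\theta\in\Theta_{k,y}\cap\omega:\ \omega\subseteq\omega^*(k,y,\theta)\}}w(\theta)(\nu_{\omega,\theta}-u_\omega)\,d\theta.$$

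### Step 5. The sum in (5.5)

Each $w_{\omega,k,y}$ is supported in $\omega$ and has integral zero. Let $\omega'$ run over the maximal members of $\mathcal C$ strictly inside $\omega$. All tops belong to $\mathcal C$, so $i(\omega')\le i(\omega)+1$. For the same reason, Lebesgue's differentiation theorem gives $|w|\le2^{i(\omega)}$ almost everywhere on $\omega\setminus\bigcup\omega'$. Thus
$$|w_{\omega,k,y}|\le u_\omega\int_\omega|w|+\sum_{\omega'}u_{\omega'}\int_{\omega'}|w|+|w|1_{\omega\setminus\bigcup\omega'}\lesssim2^{i(\omega)}.$$

If $w_{\omega,k,y}\ne0$, then $D_{\omega,k}(y)\le\delta$ by (b). Also
$$\sum_{k'\le k}|f_{k'}|\le N\Big(|f_k|+\sum_{j<k-N}|B_j|\Big).$$
So in this case (4.1) gives
$$\mu(\omega)\Big\langle\sum_{k'\le k}|f_{k'}|\Big\rangle_{\omega,k}(y)\lesssim n\big(D_{\omega,k}(y)+2^{n-N}\big)\lesssim n^{-20}.$$

By this and (5.1), Lemma 7 applies to each family $\mathcal F_{i,p}\subset\mathcal C$ with
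$$\alpha=2^i,\quad\Lambda=n^{10},\quad t=n^{-2},\quad H=2^{(d+1)N}.$$
Here $\sum|J|\lesssim2^{dN}\|f\|_1$ and $X\lesssim n\|f\|_1$. The maximal function belonging to one family is therefore at most $n^{-2}$ outside a set of measure
$$\lesssim\big(2^{-N}+n^4\cdot n^{-10}\cdot n\cdot n^2\big)\|f\|_1\lesssim n^{-3}\|f\|_1.$$
There are $O(n^2)$ families. Hence the sum in (5.5) contributes $O(1)$ outside a set of measure $O(n^{-1}\|f\|_1)$.

### Step 6. The integral in (5.5)

Its contribution is at most
$$\int|w(\theta)|\sum_{\omega\in\mathcal M(\theta)}\Gamma_{\theta,\omega}\,d\theta,\qquad\Gamma_{\theta,\omega}=\big[T_k^{u_\omega}(b1_{\{y:\,k\in I(y)\}})\big]^*,\tag{5.6}$$
where $I(y)=I_{\theta,\omega}(y)\subset Z(y)$ is the interval in (a). Fix $\theta$ and $\omega$, and write $\Gamma=\Gamma_{\theta,\omega}$ and $\mu=\mu(\omega)$. We have three bounds for $\Gamma$.

First, Lemma 8 gives
$$|\{\Gamma>t\}|\lesssim t^{-1}\log^2n\,\|f\|_1.\tag{5.7}$$

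Second, (3.2) gives $\Gamma\lesssim\sum_k\chi_{\omega,k}*(|b|1_{\{k\in I\}})$. If $k\in I(y)$, then $k>\kappa(y,\theta)$, so $\langle|b|\rangle_{\omega,k}(y)\le n^2/\mu$. Lemma 4 with $A=Nn^2/\mu$ yields
$$|\{\Gamma>t\}|\lesssim t^{-2}n^4\mu^{-1}\|f\|_1.\tag{5.8}$$

Third, suppose $\mu\le\delta_1/2$. If $k\in I(y)$, then (5.4) gives $k'\ge k$ with $\langle|b|\rangle_{\omega,k'}(y)>\delta_1/(2\mu)$. Hence $M_\omega b>\delta_1/(2\mu)$ on $y+R_{\omega,k}$, and
$$|\{\Gamma>0\}|\lesssim\mu\delta_1^{-1}\|f\|_1.\tag{5.9}$$

Put $t_1=n^4/\mu$. Put $t_0=\delta_1/\mu$ if $\mu\le\delta_1/2$, and $t_0=1/n$ otherwise. In both cases $t_1/t_0\le4n^{30}$. Use (5.9) for $1/n<t<t_0$, (5.7) for $t_0<t<t_1$, and (5.8) for $t>t_1$. This gives
$$\|(\Gamma-1/n)_+\|_1=\int_{1/n}^\infty|\{\Gamma>t\}|\,dt\lesssim\log^3n\,\|f\|_1.$$

By (5.2) and $\|w\|_1\le1$, the expression (5.6) is at most a constant plus a function of $L^1$ norm $O(\sqrt n\log^2n\,\|f\|_1)$.

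Let $G$ be the sum of this function and the two $L^1$ contributions from Step 3. Let $E$ be the union of $E_0$ and the exceptional sets from Section 4 and Step 5. This proves Proposition 3, and with it Theorems 1 and 2. ∎

## References

[B] A. Bhojak, *On sharpness of L log L criterion for weak type (1,1) boundedness of rough operators*, C. R. Math. 362 (2024), 1205–1213.

[CJi] Y. Chen, Z. Ji, *Hausdorff–Choquet angular spaces and weak-type (1,1) bounds for rough maximal operators*, arXiv:2609.03785.

[CJ] M. Christ, J.-L. Journé, *Polynomial growth estimates for multilinear singular integral operators*, Acta Math. 159 (1987), 51–80.

[CR] M. Christ, J. L. Rubio de Francia, *Weak type (1,1) bounds for rough operators II*, Invent. Math. 93 (1988), 225–237.

[HLTX] G. Hu, X. Lai, X. Tao, Q. Xue, *An endpoint estimate for the maximal Calderón commutator with rough kernel*, arXiv:2403.15758.

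[KL] B. Krause, M. Lacey, *Sparse bounds for maximally truncated oscillatory singular integrals*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).

[L] X. Lai, *Weak (1,1) estimate for maximal truncated rough singular integral operator*, arXiv:2508.17737.

[LX] X. Lai, L. Xu, *Weak type (1,1) bound criterion for maximal truncated singular integral operators with rough kernels*, arXiv:2610.15820.

[LN] A. Lerner, F. Nazarov, *Intuitive dyadic calculus: the basics*, Expo. Math. 37 (2019), 225–265.

[S] A. Seeger, *Singular integral operators with rough convolution kernels*, J. Amer. Math. Soc. 9 (1996), 95–105.

[SSS] A. Seeger, C. Smart, B. Street, *Multilinear singular integral forms of Christ–Journé type*, Mem. Amer. Math. Soc. 257 (2019).

[STW] A. Seeger, T. Tao, J. Wright, *Singular maximal functions and Radon transforms near L¹*, arXiv:math/0205156.

[St] A. Stefanov, *Weak type estimates for certain Calderón–Zygmund singular integral operators*, Studia Math. 147 (2001), 1–13.
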